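\documentclass{llncs}
\usepackage{times}
\usepackage[UKenglish]{babel}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{A Kakeya Attack on the Growth Rate in the\\ Erd\H{o}s Discrepancy Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Erd\H{o}s conjectured, and Tao proved, that every infinite $\pm1$ sequence has
unbounded sums along homogeneous arithmetic progressions. Erd\H{o}s also
suggested that on the interval $[1,N]$ some such sum must have order $\log N$,
but the published lower bounds for general sequences involve iterated
logarithms. We show that his rate is correct, up to $o(1)$ in the exponent, on
a suitable translate of $[1,N]$. For every large $N$ there is an interval of
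$N$ integers on which every $\pm1$ sequence has discrepancy at least
$(\log N)^{1-o(1)}$, whereas one fixed sequence has discrepancy $O(\log N)$ on
all intervals of that length. It follows that the range of common differences
needed to force a sum greater than $C$ is $\exp(C^{1+o(1)})$. The proof uses
neither Tao's theorem nor any result on correlations of multiplicative
functions.
\end{abstract}

\section{Introduction}

A basic question of discrepancy theory is how evenly two colours can be spread
over arithmetic progressions. For the family of all progressions in an interval
of length $N$ the answer is known: the smallest achievable imbalance has order
$N^{1/4}$, by theorems of Roth~\cite{Roth} and of Matou\v{s}ek and
Spencer~\cite{MS}. Much less is known for \emph{homogeneous} progressions,
which consist of consecutive multiples of an integer $d$. For an interval $I$
of integers and $f:I\to\{\pm1\}$ put
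\[
\disc(f,I)=\max_{d\ge1}\ \max_{J\subseteq I}\
\Big|\sum_{n\in J,\ d\mid n}f(n)\Big|,\qquad \disc(I)=\min_f\disc(f,I),
\]
where $J$ runs over subintervals. This quantity depends on the position of $I$
as well as on its length. For $I=[1,N]$ it agrees, up to a factor of $2$, with
the usual discrepancy defined by the sums $f(d)+f(2d)+\dots+f(kd)$, $kd\le N$.

Erd\H{o}s~\cite{Erdos} conjectured that $\disc([1,N])$ tends to infinity, and
suggested that it is at least $c\log N$. A modification of the character modulo
$3$ shows that nothing stronger can be true~\cite{BCC}. Konev and
Lisitsa~\cite{KL} proved with a SAT solver that every $\pm1$ sequence of length
$1161$ has a sum $f(d)+\dots+f(kd)$ of modulus greater than $2$. They noticed
that the differences $d\le358$ already suffice, and they asked for a proof that
a person could read.

Tao~\cite{Tao} proved that the discrepancy is unbounded. His argument reduces
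the problem to multiplicative functions and then applies the logarithmically
averaged two-point Elliott conjecture~\cite{TaoE}, whose proof rests on the
work of Matom\"aki and Radziwi\l\l~\cite{MR}. McNamara~\cite{McN} made this
quantitative and obtained a small power of an iterated logarithm. Lower bounds
of logarithmic size are known for special sequences, such as modified Dirichlet
characters~\cite{BCC,KMPT}. Large lower bounds are also known for hereditary
discrepancy~\cite{NT}, but there one may delete terms from the progressions,
so these bounds do not apply to $\disc(I)$.

In this paper we determine the exponent of $\log N$ for the worst interval of
length $N$. We prove that
\[
\max_{|I|=N}\disc(I)=(\log N)^{1+o(1)}\qquad(N\to\infty).
\]
We also answer, for large $C$, the question behind the number $358$: the range
of differences that forces a sum greater than $C$ in every infinite sequence
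is $\exp(C^{1+o(1)})$. The growth of $\disc([1,N])$ itself is not settled here.

The proof has three steps. First we place $I$ so that a small subset of it
contains far more homogeneous progressions than points. This forces a sequence
of low discrepancy to be nearly periodic along some progression
(Section~\ref{sec:kakeya}). Next we replace it by an exactly periodic $\pm1$
sequence (Section~\ref{sec:model}). Finally we use integrality to find many
large and independent Fourier coefficients (Section~\ref{sec:fourier}), and we
add up their contributions (Section~\ref{sec:results}).

Several ingredients come from earlier work. The small subset is a variant of
the arithmetic Kakeya set of Green and Ruzsa~\cite{GR}, who also position
progressions with prime differences by the Chinese remainder theorem. Our union
bound over colourings is the `Occam's razor' argument of learning
theory~\cite{BEHW}, and the Fourier averaging over directions follows
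Roth~\cite{Roth}. The inequality for cyclotomic integers in the appendix is a
variant of results of Cassels~\cite{Cassels} and Loxton~\cite{Loxton}. The last
step uses classical Riesz products~\cite{Zygmund}.

\section{Kakeya Embedding}\label{sec:kakeya}

Fix $0<\varepsilon<1/12$, let $N$ be large in terms of $\varepsilon$, and put
\[
L=\log N,\qquad K=L^{1-12\varepsilon}.
\]
We shall construct an interval $I$ of length $N$ and show that
$\disc(f,I)\le K$ is impossible. Implied constants depend at most on
$\varepsilon$. We write $\E$ for an average, $e(\theta)=e^{2\pi i\theta}$,
$D_h(\theta)=\sum_{0\le j<h}e(j\theta)$, and $\den\alpha$ for the denominator
of $\alpha\in\mathbb Q/\Z$.

Apart from the estimates of Chebyshev and Mertens we need two classical facts
about primes. The first is Vinogradov's estimate~\cite[Ch.~25]{Dav}. The second
is a case of the fundamental lemma of the sieve~\cite[Ch.~2]{HR}.
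\begin{itemize}
\item[(V)] If $|\theta-a/q|\le q^{-2}$ and $\gcd(a,q)=1$, then
\[
\sum_{p\le x}e(p\theta)\ll\big(xq^{-1/2}+x^{4/5}+(xq)^{1/2}\big)(\log x)^4 .
\]
\item[(S)] There is an absolute integer $A_0\ge1$ with the following property.
If $R$ is large, $q\le R$ and $\gcd(a,q)=1$, then $(R^{A_0},2R^{A_0}]$ contains
$\gg R^{A_0}/(q\log R)$ integers $s\equiv a\pmod q$ with no prime factor up to
$R$.
\end{itemize}
Let $A=8A_0+100$ and $U=\lceil\exp(L/(\log L)^2)\rceil$, and put
\[
R=U^4,\quad H=U^5,\quad T=U^A,\quad S=U^{A+4},\quad W=S^2,\quad Z=S^3,\quad
P=ZW^5 .
\]
All these numbers are $\exp(o(L/\log L))$, and every fixed power of $L$ is
$U^{o(1)}$. Let $\mathcal G$ be the space of functions
$g(n)=\sum_{\den\alpha\le R}\hat g(\alpha)e(\alpha n)$ on $\Z$. In this section
we find a progression along which $f$ is close to an element of $\mathcal G$.

\paragraph{The interval.}
Let $Q$ be the product of the odd primes up to $L/4$. Then $Q\le N^{0.35}$, and
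$Q$ has $\omega\gg L/\log L$ prime factors. For $1\le b\le Q$ and
$x=(x_1,x_2)\in\Z^2$ define
\[
\lambda_b(x)=(b^2\bmod Q)+x_1b+x_2Q,\qquad
V=\bigcup_{b}\lambda_b\big([1,2P]^2\big)\subseteq[1,5PQ].
\]
Modulo $Q$ we have $\lambda_b(x)\equiv(b+x_1/2)^2-x_1^2/4$. For fixed $x_1$
this takes at most $\prod_{p\mid Q}(p+1)/2\le(2/3)^\omega Q$ values. Hence
\begin{equation}\label{eq:V}
|V|\le10P^2(2/3)^\omega Q .
\end{equation}

Let $\mathcal P$ be the set of primes in $(2ZQ,4ZQ]$. Given $p\in\mathcal P$
and a prime $t\in(Z/2,Z]$, let $b\in[1,Q]$ solve $tb\equiv p\pmod Q$, and put
$v=(t,(p-tb)/Q)\in[1,4Z]^2$. Then $\lambda_b(x+jv)=\lambda_b(x)+jp$. If $x$
lies in $\Omega=[1,P]^2$ and $0\le j\le W$, this number lies in $V$. We call
$(p,t,x)$ a \emph{test}. A colouring $\chi:V\to\{\pm1\}$ \emph{passes} it if
\[
\Big|\sum_{j\in J,\ s\mid\lambda_b(x)+jp}\chi(\lambda_b(x)+jp)\Big|\le K
\quad\text{for all $s\le W$ and all intervals $J\subseteq[0,W]$.}
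\]

For each $p\in\mathcal P$ select one test $(p,t,x)$, uniformly and
independently. A colouring that fails a proportion at least $W^{-4}$ of all
tests passes all the selected ones with probability at most
$\exp(-W^{-4}|\mathcal P|)$. Since $|\mathcal P|\gg ZQ/L$, by (\ref{eq:V}) this
is less than $2^{-|V|}$. We can therefore fix a selection such that
\emph{every colouring passing the selected tests fails a proportion less than
$W^{-4}$ of all tests}.

The primes in $\mathcal P$ exceed $W$. By the Chinese remainder theorem there
is $Y$ such that $\lcm(1,\dots,W)$ divides $Y$, and $p\mid Y+\lambda_b(x)$ for
every selected test. We may take
$0\le Y\le\lcm(1,\dots,4ZQ)\le\exp(N^{0.4})$. Our interval is
\[
I=(Y,Y+N].
\]

From now on suppose that $\disc(f,I)\le K$, and let $\chi(n)=f(Y+n)$ on $V$.
Each sum in a selected test is the sum of $f$ over all multiples of $sp$ in a
subinterval of $I$. So $\chi$ passes the selected tests, and hence almost all
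tests.

There are $\gg Z^2Q/L^2$ pairs $(p,t)$, and they give distinct pairs $(b,v)$.
The values of $b$ that occur with fewer than $Z^2/L^3$ directions $v$ account
for less than half of them. Hence we can fix a $b$ whose set $\mathcal D$ of
directions has $|\mathcal D|\ge Z^2/L^3$, and for which $\chi$ fails the test
for a proportion at most $2W^{-4}$ of the pairs
$(x,v)\in\Omega\times\mathcal D$. Write $\lambda=\lambda_b$. Let
$F(x)=\chi(\lambda(x))$ on $\Omega$, and $F(x)=0$ elsewhere in $\Z^2$.

When $s=1$ or $s$ is a prime in $(S,2S]$, put
\[
\|\Phi\|_{(s)}^2=\frac{s}{P^2}\sum_{x\in\Z^2,\ s\mid\lambda(x)}|\Phi(x)|^2 .
\]
This seminorm is invariant under translation by $sv$, and
$\|F\|_{(s)}^2=1+O(s/P)$ because $\gcd(s,Q)=1$. If $hs\le W$, then
\begin{equation}\label{eq:lines}
\E_{v\in\mathcal D}\Big\|\sum_{0\le j<h}F(\cdot+jsv)\Big\|_{(s)}^2\ll K^2 .
\end{equation}
Indeed, at a point $x$ with $s\mid\lambda(x)$ the inner sum has modulus at most
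$K$, unless $(x,v)$ fails or $x$ is within $4ZW$ of the boundary of $\Omega$.
On average over $v$ there are $O(P^2W^{-4})$ such points, and they contribute
$O(sh^2W^{-4})$.

\paragraph{Few frequencies.}
Let $\hat F(\alpha)=\sum_xF(x)e(-\alpha\cdot x)$, and let $\mu$ be the
probability measure on $(\mathbb R/\Z)^2$ with density $|\hat F|^2/P^2$.
Expanding the square shows that, for a random variable $\theta$,
\begin{equation}\label{eq:fejer}
|\E\,e(j\theta)|\le\frac1{2h}\ \text{ for }0<j<h
\quad\Longrightarrow\quad \E|D_h(\theta)|^2\ge\frac h2 .
\end{equation}
Put $\nu(\alpha)=\E_{v\in\mathcal D}\,e(\alpha\cdot v)$. Let $\Gamma$ be the set
of $\alpha$ such that $|\nu(j\alpha)|\ge1/(2H)$ for some $0<j<H$. Parseval's
identity, (\ref{eq:fejer}), and (\ref{eq:lines}) with $s=1$, $h=H$ give
\begin{equation}\label{eq:gamma}
1-\mu(\Gamma)\ll K^2/H .
\end{equation}

The function $\nu$ is $O(Z)$-Lipschitz, and
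$\int|\nu|^2=1/|\mathcal D|\le L^3/Z^2$. So, for a small constant $c$, any
$c/(HZ)$-separated subset of $\{|\nu|\ge1/(2H)\}$ has $O(L^3H^4)$ points. The
preimage of a square under $\alpha\mapsto j\alpha$ consists of $j^2$ smaller
squares. Therefore $\Gamma$ is covered by $H^8$ squares of side $1/Z$, and
$\Gamma-\Gamma$ by $H^{16}$ squares of side $2/Z$.

Let $\Sigma$ be the set of primes $s\in(S,2S]$ such that none of the points
$(jb/s,jQ/s)$, $0<j<s$, lies in $\Gamma-\Gamma$. Points belonging to different
primes have second coordinates at least $1/(4S^2)>2/Z$ apart. So at most
$H^{16}=U^{80}$ primes are excluded, and $|\Sigma|\gg S/L$. If $s\in\Sigma$ and
the Fourier transform of $\Phi\in\ell^2(\Z^2)$ is supported in $\Gamma$, then
\begin{equation}\label{eq:iso}
\|\Phi\|_{(s)}=\|\Phi\|_{(1)} .
\end{equation}
To see this, write $s1_{s\mid\lambda(x)}=\sum_{0\le j<s}e(j\lambda(x)/s)$ and
note that $\Phi\cdot e(j\lambda/s)$ is orthogonal to $\Phi$ when $0<j<s$.

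Write $F=G+F'$ with $\hat G=1_\Gamma\hat F$. Both parts are real, as $\Gamma$
is symmetric. For $s\in\Sigma$ we have $\|G\|_{(s)}\le1$ by (\ref{eq:iso}), so
\[
\|F'\|_{(s)}^2=\|G\|_{(s)}^2-\|F\|_{(s)}^2+2\langle F,F'\rangle_{(s)}
\le O(S/P)+\frac{4S}{P^2}\sum_{x\in\Omega,\ s\mid\lambda(x)}|F'(x)| .
\]
For $x\in\Omega$ the number $\lambda(x)\in[1,N]$ has at most $L$ prime factors
in $\Sigma$. By Cauchy--Schwarz and (\ref{eq:gamma}), it follows that
$\E_{s\in\Sigma}\|F'\|_{(s)}^2\ll L^2KH^{-1/2}\le U^{-2}$. Thus
(\ref{eq:lines}) with $h=U$, averaged over $s\in\Sigma$, remains true with $G$
in place of $F$. By (\ref{eq:iso}) this says
\begin{equation}\label{eq:dil}
\E_{v\in\mathcal D}\int_\Gamma\E_{s\in\Sigma}|D_U(s\,\alpha\cdot v)|^2\,
d\mu(\alpha)\ll K^2 .
\end{equation}

\paragraph{Rational frequencies.}
Let $\mathfrak M$ be the set of $\theta$ within $U^3/S$ of a fraction with
denominator at most $R$. Suppose that $\theta\notin\mathfrak M$ and $0<j<U$.
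Dirichlet's theorem gives a reduced fraction $a/q$ with $q\le S/U^3$ and
$|j\theta-a/q|\le U^3/(qS)$, and necessarily $q>U^3$. By (V),
$\E_{s\in\Sigma}\,e(js\theta)\ll L^5U^{-3/2}$; the excluded primes are too few
to matter. So (\ref{eq:fejer}) applies with $h=U$, and (\ref{eq:gamma}) and
(\ref{eq:dil}) give
\begin{equation}\label{eq:minor}
\E_{v\in\mathcal D}\ \mu\{\alpha:\alpha\cdot v\notin\mathfrak M\}\ll K^2/U .
\end{equation}

Put $\rho(x,v)=\min_{g\in\mathcal G}\E_{0\le j<T}|F(x+jv)-g(j)|^2$. This is the
squared norm of a fixed linear projection of the vector $(F(x+jv))_{j<T}$.
By Parseval's identity,
\begin{align*}
\frac1{P^2}\sum_{x\in\Z^2}\rho(x,v)
&=\int\min_{g\in\mathcal G}\E_{0\le j<T}|e(j\alpha\cdot v)-g(j)|^2\,d\mu(\alpha)\\
&\le\mu\{\alpha:\alpha\cdot v\notin\mathfrak M\}+(2\pi TU^3/S)^2 .
\end{align*}
Here $TU^3/S=1/U$. More than half of the pairs
$(x,v)\in\Omega\times\mathcal D$ pass their test and have $x+Wv\in\Omega$. By
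(\ref{eq:minor}), one of these has $\rho(x,v)\le U^{-0.9}$. Let $p$ be the prime
belonging to $v$. Choose $n_0$ with $n_0p\equiv\lambda(x)$ modulo
$\lcm(1,\dots,W)$, and put $u(n_0+j)=F(x+jv)$ for $0\le j<T$. For $s\le W$ we
have $s\mid n_0+j$ exactly when $s\mid\lambda(x)+jp$. The space $\mathcal G$ is
closed under translations and under taking real parts, so we have proved the
following.

\begin{proposition}\label{prop:window}
If $\disc(I)\le K$, then there are an interval $I_0$ of length $T$, a function
$u:I_0\to\{\pm1\}$ and a real function $g\in\mathcal G$ such that
\[
\disc(u,I_0)\le K\qquad\text{and}\qquad\E_{n\in I_0}|u(n)-g(n)|^2\le U^{-0.9}.
\]
\end{proposition}

\section{Periodic Model}\label{sec:model}

Let $u$ and $g$ be as in Proposition~\ref{prop:window}, and let
$M=\lcm(1,\dots,R)$. We now replace $g$ by a $\pm1$ function on $\Z/M\Z$. Norms
of functions on this group are taken with respect to the uniform probability
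measure.

Although $M$ is much larger than $T$, averages over intervals can be compared
with averages over $\Z/M\Z$. Suppose that the frequencies of a trigonometric
polynomial have denominators at most $R^4$, and that the moduli of its
coefficients sum to $O(R^5)$. Summing geometric series shows that its average
over any interval of length at least $R^{20}$ equals its constant coefficient
up to $O(R^{-10})$. We call this \emph{transfer}. Applied to $g^2/\|g\|_2^2$ it
gives $\|g\|_2^2=1+O(U^{-0.45})$. Since $g$ has at most $R^2$ frequencies,
$\sum|\hat g(\alpha)|\le2R$, so transfer applies to all the polynomials below.

\paragraph{Dilations.}
Let $S_1=R^{A_0}$, so that $T=S_1^2R^{25}$. Choose $s$ uniformly among the
integers in $(S_1,2S_1]$ coprime to $M$. By (S) there are $\gg S_1/L$ of them,
and
\begin{equation}\label{eq:sieve}
\Pr(s\equiv a\bmod q)\gg\frac1{qL}\qquad(q\le R,\ \gcd(a,q)=1).
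\end{equation}
Let $\eta_s^2$ be the average of $|u(sm)-g(sm)|^2$ over the $m$ with
$sm\in I_0$. The identity $(u-g)^2=g^2-1+2u(u-g)$ and transfer give
$\eta_s^2\ll U^{-0.45}+\E_m|u(sm)-g(sm)|$. Let $k(n)$ be the number of divisors
of $n$ in $(S_1,2S_1]$. Then
\[
\E_{n\in I_0}k(n)^2\ll\sum_{S_1<s,s'\le2S_1}\frac{\gcd(s,s')}{ss'}\ll L .
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:eta}
\E_s\eta_s^2\ll U^{-0.45}+L\,\E_{n\in I_0}k(n)|u(n)-g(n)|\ll U^{-0.4}.
\end{equation}

Put $X_0=U^{1/5}$ and let $h\le X_0$. Every sum $\sum_{j<h}u(s(m+j))$ whose
arguments lie in $I_0$ has modulus at most $K$. We take the mean square over
$m$ and $s$, and replace $u$ by $g$ using (\ref{eq:eta}). By transfer,
\begin{equation}\label{eq:gh}
\sum_\alpha|\hat g(\alpha)|^2\,\E_s|D_h(s\alpha)|^2\ll K^2 .
\end{equation}
Suppose that $\den\alpha=q\in[2,R]$, and let $h$ be the largest power of $2$
not exceeding $\min(q/2,X_0)$. Then $|D_h(j/q)|\gg h$ for $1\le j\le q/(2h)$.
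Among these $j$ there are $\gg q/(hL^2)$ coprime to $q$: use $j=1$ if
$q/(2h)\le L^2$, and the primes not dividing $q$ otherwise. By
(\ref{eq:sieve}), $\E_s|D_h(s\alpha)|^2\gg h/L^3$. Summing (\ref{eq:gh}) over
the powers of $2$ up to $X_0$ therefore gives
\begin{equation}\label{eq:genergy}
\sum_\alpha\min(\den\alpha,X_0)\,|\hat g(\alpha)|^2\ll L^6 .
\end{equation}

\paragraph{Rounding to signs.}
Let $g_y$ be the part of $g$ with denominators at most $y$. Consider
$\Delta=g_{2y}-g_y$, where $1\le y\le X_0/2$. By (\ref{eq:genergy}),
$\|\Delta\|_2^2\ll L^6/y$. We have
\[
\|\Delta\|_4^4=\sum_\gamma\Big|\sum_{\alpha+\alpha'=\gamma}
\hat\Delta(\alpha)\hat\Delta(\alpha')\Big|^2 .
\]
The $\gamma$ with $\den\gamma\le y^{3/4}$ contribute at most
$y^{3/2}\|\Delta\|_2^4$. Now let $r=\den\gamma>y^{3/4}$. If $q=\den\alpha$
occurs in the inner sum, then
$2y\ge\den(\gamma-\alpha)\ge qr/\gcd(q,r)^2$, so $\gcd(q,r)>\sqrt{r/2}$. Since
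$r$ has $O(r^{1/6})$ divisors, the inner sum has $O(y^2r^{-1/3})=O(y^{7/4})$
terms. Cauchy--Schwarz gives $\|\Delta\|_4^4\ll y^{7/4}\|\Delta\|_2^4$, and so
$\|\Delta\|_4\ll L^3y^{-1/16}$.

Let $y_1$ and $y_0$ be the largest powers of $2$ not exceeding $X_0$ and
$X_0^{1/8}$, respectively. Put $g'=g_{y_1}$ and $g''=g_{y_0}$. Summing the last
bound over powers of $2$, and using (\ref{eq:genergy}) and transfer, we obtain
\[
\E_{I_0}|g'-g''|^4\ll L^{12}X_0^{-1/32},\qquad \E_{I_0}|u-g'|^2\ll L^6/X_0 .
\]
Since $|g''|\le2y_0$, we have $|u-g'|\le3y_0+|g'-g''|$, and therefore
\[
|u-g'|^4\le36y_0^2|u-g'|^2+16|g'-g''|^4 .
\]
Also $|g'^2-1|\le|u-g'|(2+|u-g'|)$. Hence
$\E_{I_0}(g'^2-1)^2\ll L^{12}X_0^{-1/32}$, and by transfer the same bound holds
on $\Z/M\Z$. Let $\psi=1$ where $g'\ge0$, and $\psi=-1$ elsewhere. Then
$|\psi-g'|\le|g'^2-1|$, which gives
\begin{equation}\label{eq:close}
\|\psi-g\|_2^2\le U^{-1/200}.
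\end{equation}

Put $X=U^{1/500}$. For $d\le X$, let $\psi^{(d)}(x)$ be the average of $\psi$
over the class of $x$ modulo $d$. Equivalently, $\psi^{(d)}$ is the part of
$\psi$ with denominators dividing $d$. Define $g^{(d)}$ in the same way.

\begin{proposition}\label{prop:model}
If $\disc(I)\le K$, then there is $\psi:\Z/M\Z\to\{\pm1\}$ such that
\begin{itemize}
\item[(a)] $\sum_\alpha\min(\den\alpha,X)\,|\hat\psi(\alpha)|^2\le L^7$;
\item[(b)] $|\psi^{(d)}(0)|\le1/2$ for every $d\le X$;
\item[(c)] $|\sum_{j\in J}\psi^{(d)}(aj)|\le2K$ for every $d\le X$, every $a$
coprime to $d$, and every interval $J$ of length at most $d$.
\end{itemize}
\end{proposition}
\begin{proof}
Part (a) follows from (\ref{eq:genergy}) and (\ref{eq:close}). By
(\ref{eq:close}) we also have
\[
\sum_{x\bmod d}|\psi^{(d)}(x)-g^{(d)}(x)|\le d\,\|\psi-g\|_2=o(1),
\]
so for (b) and (c) it is enough to estimate $g^{(d)}$.

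By transfer, $g^{(d)}(0)$ is within $o(1)$ of the average of $g$ over the
multiples of $d$ in $I_0$. This is within $O(d^{1/2}U^{-0.45})$ of the same
average of $u$, which is $O(Kd/T)$. This proves (b).

For (c), use (\ref{eq:sieve}) and (\ref{eq:eta}) to choose
$s\equiv a\pmod d$ with $\eta_s\le U^{-0.1}$. Average the sum
$\sum_{j\in J}u(s(j+md))$ over all $m$ for which its arguments lie in $I_0$.
The average has modulus at most $K$. The intervals $J+md$ are disjoint, so
replacing $u$ by $g$ changes it by $O(d\eta_s)=o(1)$. Since $s$ is coprime to
$M$, transfer shows that the new average is $\sum_{j\in J}g^{(d)}(aj)+o(1)$.
\qed
\end{proof}

\section{Large Fourier Coefficients}\label{sec:fourier}

Let $\psi$ be as in Proposition~\ref{prop:model}. A frequency $1/q$ contributes
an oscillation of order $q|\hat\psi(1/q)|$ to the partial sums of $\psi$.
Accordingly, for $q\le X$ and $a\in(\Z/q\Z)^*$ we put
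\[
c_q(a)=q\,\hat\psi(a/q),\qquad
E_q=q\sum_{\den\alpha=q}|\hat\psi(\alpha)|^2,\qquad
\Theta_q=q\sum_{q\mid\den\alpha}|\hat\psi(\alpha)|^2 .
\]
Norms of functions on $(\Z/q\Z)^*$ are again taken with respect to the uniform
probability measure. Thus $\|c_q\|_2^2=\kappa_qE_q$, where
$\kappa_q=q/\varphi(q)$. By Proposition~\ref{prop:model}(a),
\begin{equation}\label{eq:theta}
\sum_{q\le X}E_q\le L^7,\qquad
\Theta_q\le\sum_{r\le X'/q}\frac{E_{qr}}r+\frac{qL^7}{X'}
\quad(q\le X'\le X).
\end{equation}
Let $\delta=1/\log L$. For every $q\le X$,
\begin{equation}\label{eq:euler}
\max\Big(\kappa_q,\ \sum_{r\mid q}r^{\delta-1}\Big)
\le\prod_{p\mid q}(1-p^{\delta-1})^{-1}\ll(\log L)^3 .
\end{equation}
Indeed, $p^\delta\le e$ for $p\le L$, so Mertens' estimate handles these primes.
There are at most $L$ other prime factors, and each has $p^{\delta-1}\le e/L$.

We now use the fact that $\psi$ takes integer values. Call a function on
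$(\Z/q\Z)^*$ \emph{integral} if it has the form
$\beta(a)=\sum_{z\bmod q}n_ze(-az/q)$ with $n_z\in\Z$. Its values are the
conjugates of an algebraic integer. If $\beta\ne0$, their product is a non-zero
integer, and so $\|\beta\|_2\ge1$. In all cases,
\begin{equation}\label{eq:norm}
\|\beta\|_2\le\|\beta\|_2^2 .
\end{equation}
In Appendix~\ref{sec:cyc} we prove the further inequality
\begin{equation}\label{eq:house}
\|\beta\|_\infty\le\kappa_q^{C(\varepsilon)}\|\beta\|_2^{2+2\varepsilon}.
\end{equation}

\begin{lemma}\label{lem:section}
For each $q\le X$ there is a random integral function $\beta$ with
$\E\beta=c_q$ and $\E\|\beta\|_2^2\le\kappa_q\Theta_q$. Consequently
$\sqrt{E_q}\le\|c_q\|_2\le\kappa_q\Theta_q$.
\end{lemma}
\begin{proof}
For a prime $p\mid M$, let $p^m$ and $p^k$ be the exact powers of $p$ dividing
$M$ and $q$. Choose integers $h_p\in[0,p^{m-k})$ uniformly and independently.
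Define $\iota:\Z/q\Z\to\Z/M\Z$ by
\[
\iota(z)\equiv(z\bmod p^k)+p^kh_p\pmod{p^m}\qquad\text{for all }p\mid M,
\]
where $z\bmod p^k$ is the least non-negative residue. Put
$\beta(a)=\sum_z\psi(\iota(z))e(-az/q)$. Each $\iota(z)$ is uniformly
distributed on the class of $z$ modulo $q$, so $\E\beta=c_q$.

Let $\alpha$ be a frequency of $\psi$ with $q\nmid\den\alpha$. Choose $p\mid q$
with $p^k\nmid\den\alpha$. Then $\den\alpha$ divides $\iota(z+q/p)-\iota(z)$.
So $z\mapsto e(\alpha\iota(z))$ has period $q/p$, and it is orthogonal to
$e(az/q)$ for every unit $a$. Hence $\beta$ does not change if $\psi$ is
replaced by its part $\psi'$ with denominators divisible by $q$. By Parseval's
identity on $\Z/q\Z$,
\[
\E\|\beta\|_2^2\le\frac q{\varphi(q)}\sum_{z\bmod q}\E|\psi'(\iota(z))|^2
=\kappa_q\,q\,\|\psi'\|_2^2=\kappa_q\Theta_q .
\]
The last claim follows from $\|c_q\|_2\le\E\|\beta\|_2$ and (\ref{eq:norm}).
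\qed
\end{proof}

Put $B=X^{1/18}$, so that $\log B\gg L/(\log L)^2$. We sum the bound of
Lemma~\ref{lem:section}, using (\ref{eq:euler}) and (\ref{eq:theta}) with
$X'=X$. This gives
\begin{equation}\label{eq:l1}
\sum_{q\le B^6}\|c_q\|_2\le L^8 .
\end{equation}
The next lemma provides a large coefficient just beyond any given modulus.

\begin{lemma}\label{lem:heavy}
For every $d\le B$ there is $q\nmid d$ such that
\[
\lcm(d,q)\le d\exp\big(13(\log L)^2\big)\qquad\text{and}\qquad
\|c_q\|_1\ge L^{-11\varepsilon}.
\]
\end{lemma}
\begin{proof}
Let $\psi_q$ be the part of $\psi$ with denominator exactly $q$. By
Proposition~\ref{prop:model}(b), the function
\[
x\mapsto\psi(dx)-\psi^{(d)}(0)=\sum_{q\nmid d}\psi_q(dx)
\]
has modulus at least $1/2$ everywhere. As $dx$ is uniformly distributed on the
multiples of $\gcd(q,d)$ modulo $q$, the term $\psi_q(dx)$ has mean square at
most $E_q\gcd(q,d)/q$. The sum of the terms with $q>B^2$ has mean square at
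most $dL^7/B^2=o(1)$. Put $w(q)=(\gcd(q,d)/q)^\delta$ if $q\nmid d$, and
$w(q)=0$ otherwise. Since $\delta<1/2$, the triangle inequality gives
\[
\sum_{q\le B^2}w(q)\sqrt{E_q}\ge1/4 .
\]
Note that $w(q)\le r^\delta w(qr)$ for all $q$ and $r$. Apply
Lemma~\ref{lem:section}, then (\ref{eq:theta}) with $X'=B^6$, and then
(\ref{eq:euler}). We obtain
\[
\sum_{q\le B^6}w(q)E_q\gg(\log L)^{-6}.
\]

Now fix $q\le B^6$ that maximises $w(q)\sqrt{E_q}$. By (\ref{eq:l1}) the
maximum is at least $L^{-9}$. In particular $q\nmid d$ and $E_q\ge L^{-18}$.
Since $E_q\le L^7$, we also have $w(q)\ge L^{-13}$, which is the required bound
for $\lcm(d,q)/d=q/\gcd(q,d)$.

It follows that $qL^{25}\le B^6$. By maximality,
$E_{qr}\le r^{2\delta}E_q\ll E_q$ for $r\le L^{25}$. So (\ref{eq:theta}) with
$X'=qL^{25}$ gives $\Theta_q\ll E_q\log L$. Put $\sigma=\|c_q\|_2^2$, so that
$0<\sigma\le L^8$, and let $\beta$ be as in Lemma~\ref{lem:section}. Then
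\[
\sigma=\E\langle\beta,c_q\rangle,\qquad\E\|\beta\|_2^2\ll\sigma\log L .
\]
If $\|\beta\|_2\le L^5$, then (\ref{eq:house}) gives
$|\langle\beta,c_q\rangle|\le
\kappa_q^{C(\varepsilon)}L^{10\varepsilon}\|\beta\|_2^2\|c_q\|_1$. Otherwise
$|\langle\beta,c_q\rangle|\le L^4\|\beta\|_2\le L^{-1}\|\beta\|_2^2$. Hence
\[
1\ll\big(\kappa_q^{C(\varepsilon)}L^{10\varepsilon}\|c_q\|_1+L^{-1}\big)\log L,
\]
and (\ref{eq:euler}) completes the proof.
\qed
\end{proof}

To add up the coefficients found in this way we use a Riesz product. We also
need Bernstein's inequality~\cite{Zygmund}, in the following form: a polynomial
of degree at most $m$ that is bounded by $1$ on $[-1,1]$ has derivative of
modulus at most $m$ at $0$.

\begin{lemma}\label{lem:riesz}
Let $\Phi:\Z/d\Z\to\mathbb R$ satisfy $\sum_\gamma|\hat\Phi(\gamma)|\le\Lambda$,
where $\Lambda\ge2$. Suppose that each of the frequencies
$\gamma_1,\dots,\gamma_n$ lies outside the group generated by the preceding
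ones. Then
\[
\sum_{i=1}^n|\hat\Phi(\gamma_i)|\ll(\|\Phi\|_\infty+1)\log\Lambda .
\]
\end{lemma}
\begin{proof}
Consider representations $\gamma=\sum_ie_i\gamma_i$ with $e_i\in\{0,\pm1\}$.
Given $\gamma$ and $e_{i+1},\dots,e_n$, the hypothesis determines whether
$e_i=0$. So each $\gamma$ has at most $2^k$ representations with exactly $k$
non-zero coefficients, and $0$ has only the trivial one.

Write $\hat\Phi(\gamma_i)=\zeta_i|\hat\Phi(\gamma_i)|$ with $|\zeta_i|=1$, and
put
\[
\Pi(t)=\E_x\,\Phi(x)\prod_{i=1}^n
\big(1+t\,\mathrm{Re}(\zeta_ie(\gamma_ix))\big).
\]
For $-1\le t\le1$ the product is non-negative and has mean $1$, so
$|\Pi(t)|\le\|\Phi\|_\infty$. We have $\Pi'(0)=\sum_i|\hat\Phi(\gamma_i)|$. By
the count above, every coefficient of $\Pi$ has modulus at most $\Lambda$.
Deleting the terms of degree greater than $m=\lceil\log_2\Lambda\rceil$
therefore changes $\Pi$ by at most $1$ on $[-1/2,1/2]$. Bernstein's inequality
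gives $\Pi'(0)\le2m(\|\Phi\|_\infty+1)$.
\qed
\end{proof}

\section{Results}\label{sec:results}

We begin with the upper bound, which comes from the well-known sequence studied
in~\cite{BCC}. For $n=3^jm$ with $3\nmid m$, let $f(n)=\pm1$ according as
$m\equiv\pm1\pmod3$. This function is completely multiplicative, so its sum
over at most $N$ consecutive multiples of $d$ is, up to sign, its sum over at
most $N$ consecutive integers. In the latter sum the terms with a given $j$
alternate in sign, and at most one term has $j\ge\lceil\log_3N\rceil$.

\begin{proposition}\label{prop:upper}
There is a $\pm1$ sequence $f$ such that
$\disc(f,I)\le\lceil\log_3N\rceil+1$ for every $N$ and every interval $I$ of
$N$ positive integers.
\end{proposition}

Our main result says that no sequence achieves a smaller power of $\log N$.

\begin{theorem}\label{thm:main}
Let $\gamma<1$. For every sufficiently large $N$ there is an interval
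$I\subseteq[1,\exp(\sqrt N)]$ of length $N$ such that every $f:I\to\{\pm1\}$
satisfies $\disc(f,I)>(\log N)^\gamma$. Consequently
\[
\max_{|I|=N}\disc(I)=(\log N)^{1+o(1)} .
\]
\end{theorem}
\begin{proof}
Choose $0<\varepsilon<1/12$ with $1-12\varepsilon\ge\gamma$. Let $I$ be the
interval of Section~\ref{sec:kakeya}, and suppose that $\disc(I)\le K$. Let
$\psi$ be given by Proposition~\ref{prop:model}. Put
\[
n=\Big\lfloor\frac{\log B}{13(\log L)^2}\Big\rfloor\gg\frac L{(\log L)^4}.
\]
Starting from $d_0=1$, apply Lemma~\ref{lem:heavy} $n$ times. We obtain
$q_i\nmid d_{i-1}$ and $d_i=\lcm(d_{i-1},q_i)\le B$ such that
$\|c_{q_i}\|_1\ge L^{-11\varepsilon}$. Each frequency $1/q_i$ lies outside the
group generated by the preceding ones. Let $d=d_n$.

For a unit $a$ modulo $d$, with inverse $\bar a$, define a function on
$\Z/d\Z$ by
\[
\Phi_a(x)=\sum_{\alpha\ne0,\ \den\alpha\mid d}
\hat\psi(\alpha)\,\frac{e(a\alpha x)}{e(a\alpha)-1}.
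\]
It is real, it has mean zero, and
$\Phi_a(x+1)-\Phi_a(x)=\psi^{(d)}(ax)-\hat\psi(0)$.
Proposition~\ref{prop:model}(c) gives first $|\hat\psi(0)|\le2K/d$, and then
$\|\Phi_a\|_\infty\le4K$. For a non-zero reduced fraction $j/q$ with $q\mid d$,
\[
\hat\Phi_a(j/q)=\frac{c_q(\bar aj)}{q\,(e(j/q)-1)} .
\]

Let $\Lambda_a=\sum_\xi|\hat\Phi_a(\xi)|$ and
$\Xi_a=\sum_i|c_{q_i}(\bar a)|$, and choose the unit $a$ uniformly at random.
Since $\sum_{0<j<q}|e(j/q)-1|^{-1}\ll qL$, the bound (\ref{eq:l1}) gives
$\E\Lambda_a\ll L^9$. It also gives $\E\Xi_a^2\le L^{16}$. By Markov's
inequality and Cauchy--Schwarz, the units with $\Lambda_a>L^{30}$ contribute
$o(1)$ to $\E\Xi_a$. But $\E\Xi_a\ge nL^{-11\varepsilon}\ge1$. So some unit $a$
has $\Lambda_a\le L^{30}$ and $\Xi_a\ge nL^{-11\varepsilon}/2$. For this $a$,
Lemma~\ref{lem:riesz} yields
\[
\frac{L^{1-11\varepsilon}}{(\log L)^4}\ll\Xi_a
\le2\pi\sum_{i=1}^n|\hat\Phi_a(1/q_i)|\ll K\log L=L^{1-12\varepsilon}\log L .
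\]
This is false for large $N$, so $\disc(I)>K$. The last assertion follows by
Proposition~\ref{prop:upper}.
\qed
\end{proof}

We now return to the sums in the original problem. For a positive integer $C$,
let $D(C)$ be the least $D$ with the following property: every infinite $\pm1$
sequence $f$ satisfies $|f(d)+f(2d)+\dots+f(kd)|>C$ for some $d\le D$ and some
$k$. The computation in~\cite{KL} shows that $D(2)\le358$.

\begin{corollary}
We have $2^C\le D(C)\le\exp(C^{1+o(1)})$ as $C\to\infty$.
\end{corollary}
\begin{proof}
Fix $0<\gamma<1$ and let $N=\lceil\exp((2C)^{1/\gamma})\rceil$. For large $C$,
Theorem~\ref{thm:main} shows that every $f$ has a sum of modulus greater than
$2C$ over consecutive multiples of some $d$, all lying in an interval of length
$N$. This sum has at least two terms, so $d<N$. It is a difference of two sums
of the form $f(d)+\dots+f(kd)$, and one of them has modulus greater than $C$.
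Hence $D(C)\le N$.

For the lower bound, put $f(n)=(-1)^{n/2^{C-1}}$ when $2^{C-1}\mid n$. Put
$f(2^jm)=(-1)^{(m-1)/2}$ when $m$ is odd and $j<C-1$. If $d<2^C$, then along
the multiples of $d$ the signs alternate within each of these $C$ classes of
integers. So all the sums with $d<2^C$ have modulus at most $C$.
\qed
\end{proof}

\section{Discussion}

We have shown that the modified character modulo $3$ is optimal, up to $o(1)$
in the exponent, when discrepancy is measured against the length of an
interval. The same logarithmic rate holds against the size of the common
difference. In particular, the obstruction to discrepancy $C$ can be confined
to $\exp(C^{1+o(1)})$ consecutive terms of the sequence, and by
Proposition~\ref{prop:upper} it cannot be confined to $\exp(o(C))$ of them.
The argument also gives a proof of the Erd\H{o}s discrepancy theorem whose
deepest ingredients are Vinogradov's estimate and the fundamental lemma of the
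sieve. Its constants are far too large to help with particular values such as
$C=3$.

Two questions are left open. The first is whether the $o(1)$ can be removed.
The factor $L^{O(\varepsilon)}$ is lost only through (\ref{eq:house}); all the
other steps lose powers of $\log\log N$. The second is Erd\H{o}s's original
question about $[1,N]$. We choose the position of the interval modulo a large
number of primes, and this places it exponentially far from the origin. For
initial intervals the method therefore gives only a doubly logarithmic bound.

\appendix
\section{An inequality for cyclotomic integers}\label{sec:cyc}

Let $\zeta_q=e(1/q)$. For $\beta\in\mathbb Q(\zeta_q)$, let $\mathcal M(\beta)$
be the mean of the squared moduli of the conjugates of $\beta$, and let
$\mathcal H(\beta)$ be their largest modulus. Neither depends on the choice of
$q$, and both $\mathcal H$ and $\sqrt{\mathcal M}$ satisfy the triangle
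inequality. The following lemma is (\ref{eq:house}). Its proof uses the
decompositions of Cassels~\cite{Cassels}, in the manner of
Loxton~\cite{Loxton}.

\begin{lemma}
For $0<\varepsilon<1/2$ there is $C=C(\varepsilon)$ such that
$\mathcal H(\beta)\le\kappa_q^{C}\mathcal M(\beta)^{1+\varepsilon}$ for all $q$
and all $\beta\in\Z[\zeta_q]$.
\end{lemma}
\begin{proof}
We use induction on $q$. For $q=1$ the claim is
$|\beta|\le|\beta|^{2+2\varepsilon}$ for integers $\beta$. Let $q=pq'$ with $p$
prime, and let $\beta\ne0$.

Suppose that $p\mid q'$. Write $\beta=\sum_{0\le i<p}\beta_i\zeta_q^i$ with
$\beta_i\in\Z[\zeta_{q'}]$. Averaging over the $p$ extensions of each embedding
of $\mathbb Q(\zeta_{q'})$ gives $\mathcal M(\beta)=\sum_i\mathcal M(\beta_i)$.
Hence
\[
\mathcal H(\beta)\le\kappa_{q'}^C\sum_i\mathcal M(\beta_i)^{1+\varepsilon}
\le\kappa_q^C\mathcal M(\beta)^{1+\varepsilon}.
\]

Suppose now that $p\nmid q'$. Write $\beta=\sum_{0\le i<p}\beta_i\zeta_p^i$
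with $\beta_i\in\Z[\zeta_{q'}]$, and let $\beta_*$ be the mean of the
$\beta_i$. Parseval's identity on $\Z/p\Z$ gives
\[
\sum_i\mathcal M(\beta_i-\beta_*)=\frac{p-1}p\,\mathcal M(\beta).
\]
Let $v_i$ be the $i$-th term divided by the total, so that $\sum_iv_i=1$. Choose
$j$ with $v_j$ least. Since $\beta=\sum_i(\beta_i-\beta_j)\zeta_p^i$, the
induction hypothesis gives
\[
\mathcal H(\beta)\le\kappa_{q'}^C\,\mathcal M(\beta)^{1+\varepsilon}\,\Upsilon,
\qquad\text{where}\quad
\Upsilon=\sum_i\big(\sqrt{v_i}+\sqrt{v_j}\big)^{2+2\varepsilon}.
\]
It remains to show that $\Upsilon\le(p/(p-1))^C$.

Write $\max_iv_i=1-w$. Then $v_j\le w/(p-1)$ and
$\sum_iv_i^{1+\varepsilon}\le(1-w)^\varepsilon\le1-\varepsilon w$. By
concavity,
$\sum_iv_i^{1/2+\varepsilon}\le1+(p-1)^{1/2-\varepsilon}w^{1/2+\varepsilon}$.
As $(1+t)^{2+2\varepsilon}\le1+7t$ for $0\le t\le1$, we obtain
\[
\Upsilon\le\sum_iv_i^{1+\varepsilon}+7\sqrt{v_j}\sum_iv_i^{1/2+\varepsilon}
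\le1-\varepsilon w+7\sqrt{\frac w{p-1}}+\frac{7w}{(p-1)^\varepsilon}.
\]
If $(p-1)^\varepsilon\ge14/\varepsilon$, the last term is at most
$\varepsilon w/2$, and maximising over $w$ gives
$\Upsilon\le1+25/(\varepsilon(p-1))$. For the finitely many other primes,
$\Upsilon\le15$. In both cases $\Upsilon\le(p/(p-1))^C$ once $C$ is large
enough in terms of $\varepsilon$.
\qed
\end{proof}

\end{document}
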